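\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathfrak X}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathbf E}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\title{A proof of the $FP_m$-conjecture and the $\Sigma^m$-conjecture\\ for metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Bieri--Groves conjecture: a finitely generated extension of an abelian group $A$ by an abelian group $Q$ is of type $FP_m$ if and only if the $\Z Q$-module $A$ is $m$-tame. We also prove the $\Sigma^m$-conjecture, which computes all the Bieri--Neumann--Strebel--Renz invariants of a metabelian group from the first one. The sufficient condition extends to nilpotent-by-abelian groups. As an application, Sidki's weak commutativity group $\X(H)$ of a metabelian group $H$ is of type $F_m$ if and only if $H$ is.
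\end{abstract}

\section{Introduction}

For a pro-$p$ group, type $FP_m$ can be read off from homology with trivial coefficients. Kochloukova and Mendon\c{c}a \cite{KM} use this to prove a pro-$p$ fibre product theorem and to study Sidki's weak commutativity construction. It also underlies the classification of metabelian pro-$p$ groups of type $FP_m$ \cite{King,K00}. For discrete groups there is no such criterion. The discrete fibre product problem was recently settled by Cohen and Shusterman \cite{CS}. Here we settle the discrete metabelian problem.

Modules are left modules. Let $Q$ be a finitely generated abelian group. For a homomorphism $\chi$ from a group $G$ to $\R$, put $G_\chi=\{g:\chi(g)\ge0\}$. For a finitely generated $\Z Q$-module $A$, put
\[
\Delta(A)=\{0\}\cup\{\xi\in\Hom(Q,\R): A\text{ is not finitely generated over }\Z Q_\xi\}.
\]
This is the cone over the complement of the Bieri--Strebel invariant $\Sigma_A$.

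\begin{defi}
Let $\chi\in\Hom(Q,\R)$, possibly zero. A cone $\Delta\subseteq\Hom(Q,\R)$ containing $0$ (not necessarily convex) is \emph{$(m,\chi)$-tame} if
\[
\delta_1,\dots,\delta_m\in\Delta,\quad \delta_1+\dots+\delta_m\in\R_{\ge0}\,\chi
\quad\Longrightarrow\quad \delta_1=\dots=\delta_m=0 .
\]
The module $A$ is \emph{$m$-tame} if $\Delta(A)$ is $(m,0)$-tame.
\end{defi}

Let $1\to A\to G\to Q\to1$ be exact, with $G$ finitely generated and $A,Q$ abelian. The group $Q$ acts on $A$ by $a\mapsto gag^{-1}$. The \emph{$FP_m$-conjecture} of Bieri and Groves \cite{BG82} says that $G$ is of type $FP_m$ if and only if $A$ is $m$-tame.

The invariant $\Sigma^m(G;\Z)$ of \cite{BR} is the set of rays $[\chi]$ of non-zero characters for which $\Z$ is of type $FP_m$ over $\Z G_\chi$, and $\Sigma^m(G)$ is its homotopical version \cite{Renz}. The \emph{$\Sigma^m$-conjecture} (see \cite{Mei,BGK}) says that a metabelian group of type $F_m$ satisfies
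\begin{equation}\label{sigma}
\Sigma^m(G)^c=\Sigma^m(G;\Z)^c=\conv_{\le m}\Sigma^1(G)^c ,
\end{equation}
where $\conv_{\le m}$ is the union of the spherical convex hulls of subsets with at most $m$ points.

\paragraph{Previous results.}
Bieri and Strebel \cite{BS} proved the case $m=2$ of the $FP_m$-conjecture, and showed that metabelian groups of type $FP_2$ are finitely presented. \AA berg \cite{Ab} proved the conjecture for groups of finite Pr\"ufer rank. Kochloukova \cite{K96} proved it when $A$ is torsion of Krull dimension one; see also Bux \cite{Bux}. Bieri and Harlander \cite{BH} proved it for split extensions when $m=3$. Tameness was known to be necessary if the extension splits or $A$ is torsion \cite{Nos,K96}, and to be sufficient for some further explicit families \cite{GK,KrM}. To our knowledge, both implications were open in general for every $m\ge3$; compare \cite{KrM}. The $\Sigma^m$-conjecture was known for $m=2$, by Harlander and Kochloukova \cite{HK}, and for larger $m$ only under strong restrictions, notably finite Pr\"ufer rank \cite{Mei}.

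\paragraph{New results.}

\begin{thmA}\label{A}
Let $1\to A\to G\to Q\to 1$ be exact, with $G$ finitely generated and $A,Q$ abelian. Let $m\ge1$ and let $\chi\in\Hom(Q,\R)$, possibly zero. Then $\Z$ is of type $FP_m$ over $\Z G_\chi$ if and only if $\Delta(A)$ is $(m,\chi)$-tame.
\end{thmA}

\begin{corA}\label{B}
Let $G$ be as in Theorem \ref{A}.
\begin{enumerate}
\item $G$ is of type $FP_m$ $\iff$ $G$ is of type $F_m$ $\iff$ $A$ is $m$-tame.
\item If $G$ is of type $FP_m$, then \eqref{sigma} holds.
\item If $G$ is of type $FP_m$, then so are all quotients of $G$ and all extensions of the module $A$ by $Q$.
\end{enumerate}
\end{corA}

\begin{proof}
For (1), take $\chi=0$ and use that $FP_2$ implies finite presentability \cite{BS}. For (2), take $A=G'$. The case $m=1$ of the theorem identifies $\Sigma^1(G)^c=\Sigma^1(G;\Z)^c$ with the set of rays of $\Delta(A)$. As $A$ is $m$-tame, $(m,\chi)$-tameness fails for $\chi\neq0$ exactly when $\chi$ is a sum of $m$ elements of $\Delta(A)$. This gives the second equality in \eqref{sigma}. The first follows from its case $m=2$ \cite{HK} and the identity $\Sigma^m(G)=\Sigma^2(G)\cap\Sigma^m(G;\Z)$ for $m\ge2$ \cite{Renz}. Part (3) follows from (1), since tameness passes to quotients and does not depend on the extension class.
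\end{proof}

We prove the ``if'' part of Theorem \ref{A} in greater generality.

\begin{thmA}\label{C}
Let $1\to N\to G\to Q\to1$ be exact, with $G$ finitely generated and $Q$ abelian. Suppose that $N$ has a finite $G$-invariant central series whose factors are finitely generated $\Z Q$-modules. Let $\Delta$ be the union of the cones $\Delta(A)$ over these factors $A$. If $\Delta$ is $(m,\chi)$-tame, then $\Z$ is of type $FP_m$ over $\Z G_\chi$.
\end{thmA}

Sidki's group \cite{Sid} is $\X(H)=\langle H,H^\psi\mid [h,h^\psi]=1,\ h\in H\rangle$, where $H^\psi$ is a copy of $H$. The functor $\X$ preserves finite presentability and $FP_2$, but not $FP_3$ \cite{BK}. It preserves the class of soluble groups of type $FP_\infty$ \cite{KS}. Pro-$p$ analogues are proved in \cite{KM}. For metabelian groups we obtain all the intermediate degrees.

\begin{thmA}\label{D}
Let $H$ be a metabelian group and $m\ge1$. Then $\X(H)$ is of type $F_m$ if and only if $H$ is of type $F_m$.
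\end{thmA}

\paragraph{Results used.}
Apart from standard commutative and homological algebra, the proofs of Theorems \ref{A} and \ref{C} use four published facts. The last two are needed only for the ``only if'' part of Theorem \ref{A}.
\begin{itemize}
\item[(BS)] For $\xi\ne0$, we have $\xi\notin\Delta(A)$ if and only if some $\lambda\in\Z Q$ acts as the identity on $A$ and has $\xi>0$ on $\supp\lambda$ \cite[Prop.~2.1]{BS}. Hence $\Delta(A)$ is closed, and $\Delta(A)=\Delta(A_1)\cup\Delta(A/A_1)$ for submodules $A_1$.
\item[(BE)] A module $M$ over a ring $\Lambda$ is of type $FP_m$ if and only if $\varinjlim\Ext^n_\Lambda(M,M_\alpha)=0$ for all $n\le m$ and all direct systems with $\varinjlim M_\alpha=0$ \cite[Thm.~1.3]{Bieri}.
\item[(BG)] $\Delta(A)$ is a finite union of rational convex polyhedral cones \cite{BG84}.
\item[(BR)] $\Sigma^m(G;\Z)$ is open in the character sphere \cite{BR}.
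\end{itemize}

\paragraph{Method.}
We exhaust $A$ by finitely generated subgroups $A_a$ attached to large, nearly round polytopes in $Q\otimes\R$. Moving the $i$th facet outwards defines an operator $t_i$ on the permutation modules $\Z[G/A_a]$. The Koszul complex of $k$ pairwise disjoint facets has homology only in degree $k$. Translating the polytope gives binomials in the $t_i$, and the Koszul complex on these binomials is our finite approximation to a resolution. A short descending induction (Proposition \ref{vanish}) shows that, under tameness, the approximations stabilise up to degree $m$.

The use of large balls together with (BS) goes back to \cite{BS}, and the use of products of trees in Section \ref{nec} goes back to \cite{Ab}. The multigraded rings and the binomials are modelled on Cox rings \cite{Cox} and lattice ideals \cite{BaS}, but no toric geometry is needed.

\section{Exhausting the kernel}

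Until the end of Section \ref{suff}, let $G,N,Q,\Delta$ be as in Theorem \ref{C}, with no tameness assumed unless stated. Write $\pi:G\to Q$ for the projection, and regard characters of $Q$ as characters of $G$. If $Q$ is finite, then $G$ is polycyclic and Theorems \ref{A} and \ref{C} are trivial. So assume that $Q$ has rank $d\ge1$. Fix an inner product on $Q\otimes\R$, identify this space with $\Hom(Q,\R)$, and write $\hat\xi=\xi/|\xi|$.

For a finite set $I$, let $e_i$ be the standard basis of $\Z^I$, and put $e_J=\sum_{i\in J}e_i$. A \emph{path} is a sequence $a^1,a^2,\dots$ in which each $a^{k+1}-a^k$ is some $e_i$. A proper filter on $\Z^I$ is \emph{admissible} if it is translation invariant and, for any countable family of its members, some path is eventually in each of them. A statement holds for \emph{almost all} $a$ if it holds on a member of the filter. Thus finitely many such statements, and finitely many translates of them, hold simultaneously for almost all $a$.

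\begin{defi}
An \emph{$\varepsilon$-frame} consists of:
\begin{itemize}
\item a finite set $I$ and epimorphisms $\chi_i:Q\to\Z$ for $i\in I$; we write $\nu(g)=(\chi_i(g))_i$;
\item a reflexive symmetric relation $\sim$ on $I$; a subset of $I$ is \emph{independent} if no two distinct elements of it are related;
\item a division of $I$ into \emph{active} and \emph{inactive} indices;
\item an admissible filter on $\Z^I$, and finitely generated subgroups $N_a\le N$ for $a\in\Z^I$.
\end{itemize}
These must satisfy the following.
\begin{itemize}
\item[(F1)] For each $i$ and almost all $a$, $N_a\le N_{a+e_i}$, with equality if $i$ is inactive.
\item[(F2)] Each $x\in N$ lies in $N_a$ for almost all $a$. For each $g\in G$, $g^{-1}N_ag=N_{a+\nu(g)}$ for almost all $a$.
\item[(F3)] If $S$ is independent, then for almost all $a$ the group $N_a$ is normal in $N_{a+e_S}$ with abelian quotient, and $N_{a+e_J}/N_a=\bigoplus_{i\in J}N_{a+e_i}/N_a$ for all $J\subseteq S$.
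\item[(F4)] If $i$ is active, there is a unit vector $\delta_i\in\Delta$ with $|\hat\chi_j-\delta_i|<\varepsilon$ for all $j\sim i$.
\end{itemize}
\end{defi}

\begin{prop}\label{abframe}
If $N=A$ is abelian, then an $\varepsilon$-frame exists for every $\varepsilon>0$. Any given finite set of epimorphisms $Q\to\Z$ can be included among the $\chi_i$, indexed by an independent set.
\end{prop}

\begin{proof}
\emph{The polytope.} For $\lambda\in\Z Q$ acting as the identity on $A$, let $O_\lambda$ be the open set of unit vectors that are positive on $\supp\lambda$. By (BS), the sets $O_\lambda$ and the open $\varepsilon$-balls about unit vectors of $\Delta$ cover the unit sphere. Choose $\ell>0$ such that every ball of radius $\ell$ in the sphere lies in a member of this cover.

Choose distinct epimorphisms $\chi_i:Q\to\Z$, $i\in I$, including the given ones, and put
\[
P=\{x\in Q\otimes\R:\chi_i(x)+|\chi_i|\ge0\text{ for all }i\},\qquad F_i=\{x\in P:\chi_i(x)+|\chi_i|=0\}.
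\]
Note that $-\hat\chi_i\in F_i$. Write $i\sim j$ if $F_i\cap F_j\ne\emptyset$. If the $\hat\chi_i$ are sufficiently dense in the sphere, then $P$ lies in a ball about $0$ of radius as close to $1$ as we wish. Since $|x+\hat\chi_i|^2=|x|^2-1$ on $F_i$, we can arrange that $P$ is bounded and that $i\sim j$ implies $|\hat\chi_i-\hat\chi_j|<\ell$. For small $\ell$, the given epimorphisms then form an independent set. Call $i$ inactive if all $\hat\chi_j$ with $j\sim i$ lie in a single $O_\lambda$, and active otherwise. Then (F4) holds.

\emph{The filter and the subgroups.} Let $h=(|\chi_i|)_i\in\R^I$. Joining the points $\lfloor\tau h\rfloor$, $\tau\geq 0$, by unit steps gives a path
\[
c^l=\tau_lh+O(1),\qquad \tau_l\to\infty .
\]
Let the filter consist of the sets $U$ such that, for every $b\in\Z^I$, we have $c^l+b\in U$ for all large $l$. It is admissible, and the path $(c^l)$ is eventually in every member.

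Fix a finite generating set $\mathcal A$ of the $\Z Q$-module $A$, and put
\[
Q_a=\{u\in Q:\chi_i(u)+a_i\ge0\text{ for all }i\},\qquad N_a=A_a=\langle u\alpha:u\in Q_a,\ \alpha\in\mathcal A\rangle .
\]
Each $Q_a$ is finite because $P$ is bounded. Property (F2) and the inclusions in (F1) are immediate. We claim:
\begin{itemize}
\item[$(*)$] If $i\not\sim j$ and $C$ is a constant, then for almost all $a$ no $u\in Q_a$ satisfies both $\chi_i(u)+a_i\le C$ and $\chi_j(u)+a_j\le C$.
\end{itemize}
Otherwise, for some $b$ and infinitely many $l$ there is such an element $u_l\in Q_{c^l+b}$. The points $u_l/\tau_l\in Q\otimes\R$ are bounded, and any limit point lies in $F_i\cap F_j=\emptyset$. This proves $(*)$.

\emph{Proof of} (F1). Let $i$ be inactive, with corresponding $\lambda$. Let $u\in Q_{a+e_i}\setminus Q_a$, so that $\chi_i(u)+a_i=-1$, and let $v\in\supp\lambda$. If $j\sim i$, then $\chi_j(v)\ge1$, so $\chi_j(uv)+a_j\ge0$. If $j\not\sim i$, the same inequality holds for almost all $a$, by $(*)$ with $C=\max_{j,v}|\chi_j(v)|$. Thus $uv\in Q_a$, and $u\alpha=u\lambda\alpha\in A_a$ for $\alpha\in\mathcal A$.

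\emph{Proof of} (F3). Grade the Noetherian ring $\Z Q[t_i:i\in I]$ by giving $t_i$ degree $e_i$ and $u\in Q$ degree $-\nu(u)$. Then $\bigoplus_aA_a$ is a graded module over it, with $t_i$ acting by inclusion. It is generated by $\mathcal A\subseteq A_0$.

Let $i\not\sim j$. The Koszul homology of $t_i,t_j$ on this module is finitely generated, graded, and killed by $t_i$ and $t_j$. Its part of degree $a$ is therefore spanned by elements $ut^nz$, where $z$ is one of finitely many homogeneous generators and
\[
n=\nu(u)+a-\deg z\ge0,\qquad n_i=n_j=0 .
\]
By $(*)$, for almost all $a$ there are no such $u$. Hence
\[
0\to A_a\to A_{a+e_i}\oplus A_{a+e_j}\to A_{a+e_i+e_j}\to0
\]
is exact for almost all $a$. Equivalently, $A_{a+e_i}/A_a\to A_{a+e_j+e_i}/A_{a+e_j}$ is an isomorphism. If $J$ is independent and $i\in J$, iteration shows that $A_{a+e_i}/A_a\to A_{a+e_J}/A_{a+e_J-e_i}$ is an isomorphism for almost all $a$. Now (F3) follows by induction on $|J|$.
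\end{proof}

The next proposition is not needed for Theorem \ref{A}.

\begin{prop}\label{nilframe}
In general, an $\varepsilon$-frame exists for every $\varepsilon>0$.
\end{prop}

\begin{proof}
We induct on the length of the central series. Let $W$ be its last non-trivial term, and let bars denote images modulo $W$. Take an $\varepsilon$-frame $(\bar N_a)_{a\in\Z^I}$ for $G/W$. Take the $\varepsilon$-frame $(W_c)_{c\in\Z^{I'}}$ that Proposition \ref{abframe} builds from the module $W$. We use the index set $I\sqcup I'$, with no relations between $I$ and $I'$. Then (F4) is inherited.

Let ``for almost all $(a,c)$'' mean ``for almost all $a$, for almost all $c$''. This defines a translation invariant filter. To check admissibility, let $U_1\supseteq U_2\supseteq\cdots$ be members. There are a path $(a^k)$ and integers $n(k)\to\infty$ such that $(a^k,c)\in U_{n(k)}$ for almost all $c$. Choose $l_1<l_2<\cdots$ with $(a^k,c^l)\in U_{n(k)}$ for $l\ge l_k$. The points $(a^k,c^l)$ with $l_k\le l\le l_{k+1}$ form a path that is eventually in each $U_n$.

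Choose finitely generated $L_a\le N$ with $\bar L_a=\bar N_a$, and put $N_{(a,c)}=L_aW_c$. If $L\le N$ is finitely generated, then so is $L\cap W$, because $N$ is nilpotent. Hence $L\cap W\le W_c$ for almost all $c$. As $W$ is central in $N$, for such $c$ we have
\[
LW/W_c=(LW_c/W_c)\times(W/W_c)\cong\bar L\times W/W_c .
\]
For $L_1\le L$ and $W_c\le W_1\le W$, this identifies $L_1W_1/W_c$ with $\bar L_1\times W_1/W_c$. For fixed $a$, apply this with $L$ equal to
\[
\langle L_a,L_{a+e_i}\rangle,\qquad\langle L_a,x\rangle,\qquad\langle g^{-1}L_ag,L_{a+\nu(g)}\rangle,\qquad\langle L_{a+e_J}:J\subseteq S\cap I\rangle .
\]
These choices reduce (F1), the two parts of (F2), and (F3), respectively, to the same properties of the two given frames.
\end{proof}

\section{The Koszul complexes}

Fix $\chi\in\Hom(Q,\R)$ and a frame, and put $\Lambda=\Z G_\chi$. If $\chi\ne0$, adjoin a new index $0$, choose a positive $\gamma\in\chi(Q)$, and put
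\[
\hat I=I\cup\{0\},\qquad\chi_0=-\chi,\qquad\Omega=\chi(Q)\times\Z^I,\qquad e_0=(\gamma,0).
\]
If $\chi=0$, put $\hat I=I$ and $\Omega=\Z^I$, and omit every condition below that involves the index $0$.

From now on $\nu(g)=(\chi_i(g))_{i\in\hat I}\in\Omega$. For $a\in\Omega$, the group $N_a$ is defined by ignoring $a_0$. ``Almost all $a\in\Omega$'' means all $a\in\chi(Q)\times U$ for some member $U$ of the filter. For $S\subseteq\hat I$ put $S'=S\setminus\{0\}$, and call $S$ independent if $S'$ is. Let $\Omega_+$ be the monoid of elements of $\Omega$ with non-negative coordinates.

For $a\in\Omega$ define the $\Lambda$-module
\[
E(a)=\Z[\{xN_a\in G/N_a:\chi_0(x)\le a_0\}].
\]
If $\chi_0(x)=a_0$, then $E(a)\cong\Lambda\otimes_{\Z[xN_ax^{-1}]}\Z$. The group $xN_ax^{-1}$ is finitely generated nilpotent, and $\Lambda$ is free over its group ring. So \emph{$E(a)$ is of type $FP_\infty$ over $\Lambda$.}

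For $b\in\Omega_+$ and $g\in G$, (F1) and (F2) give $\Lambda$-linear maps
\begin{align*}
t^b&:E(a)\to E(a+b),& xN_a&\mapsto xN_{a+b},\\
r_g&:E(a)\to E(a+\nu(g)),& xN_a&\mapsto xgN_{a+\nu(g)},
\end{align*}
each defined for almost all $a$. Each of the identities
\[
t^bt^{b'}=t^{b+b'},\qquad t^br_g=r_gt^b,\qquad r_{g'}r_g=r_{gg'},\qquad r_g=\mathrm{id}\ \ (g\in N)
\]
holds for almost all $a$. The last identity is the reason why the extension class plays no role. It follows that the group of germs
\[
\EE=\prod_{a\in\Omega}E(a)\Big/\{\text{families that vanish for almost all }a\}
\]
is a module over the \emph{commutative} ring $R=\Z Q[t^b:b\in\Omega_+]$, with $\pi(g)$ acting as $r_g$. Grade $R$ by $\deg t^b=b$ and $\deg q=\nu(q)$. Write $t_i=t^{e_i}$ and $t_S=(t_i)_{i\in S}$.

For a finite sequence $f$ in a commutative ring and a module $M$, let $K(f;M)$ be the Koszul complex and $H_*(f;M)$ its homology. We use two standard facts: each member of $f$ annihilates $H_*(f;M)$, and $K(f,y;M)$ is the mapping cone of multiplication by $y$ on $K(f;M)$.

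Suppose that $f$ consists of homogeneous elements of $R$, and fix lifts to $G$ of the finitely many elements of $Q$ involved. For almost all $a$ we then have a complex of $\Lambda$-modules $K(f;E)_a$, whose term of degree $n$ is
\[
\bigoplus_{|J|=n}E\Big(a-\sum_{j\in J}\deg f_j\Big).
\]
The complex of germs of this family is $K(f;\EE)$. Passing to germs is exact, and a family of groups has zero group of germs exactly when almost all its members are zero. Therefore $H_n(f;\EE)=0$ if and only if $H_n(K(f;E)_a)=0$ for almost all $a$.

\begin{lemma}\label{cube}
Let $S\subseteq\hat I$ be independent. Then $H_n(t_S;\EE)=0$ for $n\ne|S'|$. If $S'$ contains an inactive index, then $H_n(t_S;\EE)=0$ for all $n$.
\end{lemma}

\begin{proof}
We compute for almost all $a$. Put $b=a-e_S$ and $B_i=N_{b+e_i}/N_b$ for $i\in S'$. Let $X$ be the set of cosets $xN_b$ with $\chi_0(x)\le a_0$, and in addition $\chi_0(x)>a_0-\gamma$ if $0\in S$. By (F3), the group $B=\bigoplus_{i\in S'}B_i=N_a/N_b$ acts freely on $X$ on the right.

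If $0\notin S$, then (F3) identifies $K(t_S;E)_a$ with
\[
\Z X\otimes_{\Z B}\bigotimes_{i\in S'}\big(\Z B_i\to\Z\big),
\]
where each factor is the augmentation map, placed in degrees $1$ and $0$. If $0\in S$, then $K(t_S;E)_a$ is quasi-isomorphic to this complex, because $t_0$ is injective. The homology of each factor is the augmentation ideal of $B_i$, which is a free abelian group, in degree $1$. It is zero if $i$ is inactive. Since $\Z X$ is free over $\Z B$, the K\"unneth formula finishes the proof.
\end{proof}

For $q\in Q$, split $\nu(q)=\nu(q)^+-\nu(q)^-$ coordinatewise into positive and negative parts. Put
\[
\beta_q=q\,t^{\nu(q)^-}-t^{\nu(q)^+}\in R .
\]
This is homogeneous of degree $\nu(q)^+$. Fix a subgroup $Q^\circ\cong\Z^d$ of finite index in $Q$.

\begin{defi}
A list $q_1,\dots,q_r\in Q^\circ$ is \emph{$m$-adequate} if it begins with a basis of $Q^\circ$ and, for every independent set $J\subseteq I$ of at most $m$ active indices (including $J=\emptyset$), it contains an element $q$ such that
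\begin{equation}\label{adequate}
\chi_j(q)>0\text{ whenever }j\sim i\text{ for some }i\in J,\qquad\text{and}\qquad\chi_0(q)\ge\gamma .
\end{equation}
\end{defi}

\begin{lemma}\label{list}
Let $m\ge0$. If $\Delta$ is $(m,\chi)$-tame, then there is $\varepsilon>0$ such that every $\varepsilon$-frame has an $m$-adequate list.
\end{lemma}

\begin{proof}
Consider the non-empty sets consisting of at most $m$ unit vectors of $\Delta$, together with $\hat\chi_0$ if $\chi\ne0$. By tameness, their convex hulls miss $0$. By compactness, these hulls are at distance at least some $\varepsilon>0$ from $0$. Normalising the point of a hull nearest to $0$ gives a unit vector $x$ on which every member of the set takes a value $\ge\varepsilon$.

Apply this to the vectors $\delta_i$, $i\in J$, given by (F4). Then $\chi_j(x)>0$ for all $j$ occurring in \eqref{adequate}, and $\chi_0(x)>0$. Take for $q$ a suitable large multiple of a rational vector close to $x$.
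\end{proof}

Given a list, put $\beta=(\beta_{q_1},\dots,\beta_{q_r})$ and
\[
K_S=K(\beta,t_S;\EE),\qquad K_{S,a}=K(\beta,t_S;E)_a .
\]
For $j\notin S$ there is an exact sequence
\begin{equation}\label{les}
H_n(K_S)\xrightarrow{\ t_j\ }H_n(K_S)\to H_n(K_{S\cup\{j\}})\to H_{n-1}(K_S).
\end{equation}
The following is the main step of the proof.

\begin{prop}\label{vanish}
If the list is $m$-adequate, then $H_n(K_S)=0$ for all $n\le m$ and all non-empty independent $S\subseteq\hat I$.
\end{prop}

\begin{proof}
We use descending induction on $|S|$. Suppose first that $|S'|>m$, or that $S'$ contains an inactive index. By Lemma \ref{cube}, $K(t_S;\EE)$ has no homology in degrees $\le m$. The same then holds for $K_S$, which is obtained from it by taking successive cones of endomorphisms.

Otherwise choose $q$ in the list satisfying \eqref{adequate} for $J=S'$, and let $i\in S$. Then $t_i$ divides $t^{\nu(q)^+}$. Both $t_i$ and $\beta_q$ annihilate $H_n(K_S)$, and $q$ is a unit. Hence $t^{\nu(q)^-}$ annihilates $H_n(K_S)$.

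On the other hand, $t^{\nu(q)^-}$ is a product of elements $t_j$ with $j\in I$ and $\chi_j(q)<0$. By \eqref{adequate}, each such $j$ lies outside $S$, and $S\cup\{j\}$ is independent. By induction and \eqref{les}, $t_j$ acts surjectively on $H_n(K_S)$ for $n\le m$. So $t^{\nu(q)^-}$ acts on $H_n(K_S)$ both surjectively and as zero.
\end{proof}

\section{Tameness is sufficient}\label{suff}

Keep a frame and an $m$-adequate list, where $m\ge0$. Put
\[
C^\infty=K(q_1-1,\dots,q_r-1;\Z Q).
\]
The maps $E(a)\to\Z Q$, $xN_a\mapsto\pi(x)$, turn $t^b$ into the identity and $r_g$ into multiplication by $\pi(g)$. They therefore give chain maps $K_{\emptyset,a}\to C^\infty$.

By admissibility there is a path in $\Z^I$ along which each of the following countably many statements eventually holds, for every value of $a_0$:
\begin{itemize}
\item the complexes $K_{S,a}$ are defined and have the vanishing given by Proposition \ref{vanish};
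\item $x\in N_{a+b}\le N_{a+b+e_i}$, for given $x\in N$, $b\in\Z^I$ and $i\in I$.
\end{itemize}
If $\chi\ne0$, insert a step $e_0$ after each step. Discard a long initial segment, and call the resulting sequence $a^1,a^2,\ldots\in\Omega$. Put $C^k=K_{\emptyset,a^k}$. This is a bounded complex of $\Lambda$-modules of type $FP_\infty$.

If $a^{k+1}=a^k+e_i$, then $t_i$ is a chain map $C^k\to C^{k+1}$ with cone $K_{\{i\},a^{k+1}}$. For each $b$ we have $\varinjlim_kE(a^k+b)=\Z Q$, so $\varinjlim_kC^k=C^\infty$. Put $\bar C^k=\cone(C^k\to C^\infty)$. By Proposition \ref{vanish}, each map $C^k\to C^{k+1}$ is bijective on $H_n$ for $n<m$ and surjective for $n=m$. Hence so is $C^k\to C^\infty$. That is,
\begin{equation}\label{conn}
H_n(\cone(C^k\to C^{k+1}))=0\quad\text{and}\quad H_n(\bar C^k)=0\qquad(n\le m).
\end{equation}

Call a bounded complex $C$ of $\Lambda$-modules \emph{$p$-small} if $\varinjlim\Ext^n_\Lambda(C,M_\alpha)=0$ for all $n\le p$ and all direct systems of modules with limit zero. Here $\Ext$ is hyper-Ext. By (BE) and induction on the length of the complex, each $C^k$ is $p$-small for all $p$.

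\begin{lemma}\label{small}
$C^\infty$ is $p$-small if and only if $\Z$ is of type $FP_p$ over $\Lambda$.
\end{lemma}

\begin{proof}
Let $F=Q/Q^\circ$, a finite group. The Koszul complex on $q_1-1,\dots,q_d-1$ is a resolution of $\Z F$, on which the remaining $q_j-1$ act as zero. So $C^\infty$ is quasi-isomorphic to $\Z F\otimes\bigwedge^*\Z^{r-d}$ with zero differential. By (BE), it is $p$-small if and only if $\Z F$ is of type $FP_p$ over $\Lambda$.

If $\Z F$ is of type $FP_p$, then so is $\Z$, which has a resolution by finite sums of copies of $\Z F$. For the converse, tensor a free resolution of $\Z$ with $\Z F$, and note that $\Lambda\otimes\Z F$ with the diagonal action is free of finite rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}, and of ``if'' in Theorem \ref{A}]
Propositions \ref{abframe} and \ref{nilframe} and Lemma \ref{list} give a frame with an $m$-adequate list. By \eqref{conn}, $\Ext^n_\Lambda(\bar C^1,M)=0$ for all modules $M$ and all $n\le m$. Hence $\Ext^n_\Lambda(C^\infty,M)\to\Ext^n_\Lambda(C^1,M)$ is injective for $n\le m$. Since $C^1$ is $m$-small, so is $C^\infty$. Apply Lemma \ref{small}.
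\end{proof}

\section{Tameness is necessary}\label{nec}

Now let $N=A$ be abelian. Assume that $\Z$ is of type $FP_m$ over $\Z G_\chi$ but that $\Delta=\Delta(A)$ is not $(m,\chi)$-tame. We derive a contradiction.

\subsection*{Step 1: a minimal integral relation}

There is a relation $\delta_1+\dots+\delta_m=\kappa\chi$ with $\kappa\ge0$ and with $\delta_i\in\Delta$ not all zero. If $\chi\ne0$, then (BR) allows us to replace $[\chi]$ by any nearby ray. If $\kappa=0$, take any nearby rational ray. If $\kappa>0$, use (BG) to move the $\delta_i$ to nearby rational points of $\Delta$, and take the ray of their sum. So we may assume that $\chi=0$ or $\chi(Q)=\Z$. In the second case take $\gamma=1$. In both cases $\Omega=\Z^{\hat I}$.

Let $s$ be minimal such that $\Delta$ is not $(s,\chi)$-tame, so $1\le s\le m$. By (BG), the solutions of $\delta_1+\dots+\delta_s=\kappa\chi$ with $\delta_i\in\Delta$ and $\kappa\geq0$ form a finite union of rational polyhedral cones. So there is a rational solution with the $\delta_i$ not all zero. By minimality of $s$, these $\delta_i$ are non-zero and lie on distinct rays. Clearing denominators, we get distinct epimorphisms $\chi_1,\dots,\chi_s:Q\to\Z$ in $\Delta$ and a relation
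\begin{equation}\label{rel}
\sum_{i\in S}n_i\chi_i=0,\qquad n_i\in\Z_{>0}.
\end{equation}
Here $S=\{1,\dots,s\}$ if $\kappa\chi=0$, and $S=\{0,1,\dots,s\}$ otherwise.

By Proposition \ref{abframe} and Lemma \ref{list}, there is a frame which contains $S'=\{1,\dots,s\}$ as an independent set and has an $(s-1)$-adequate list. Form $C^k$ and $\bar C^k$ as in Section \ref{suff}, using the path $(c^l)$. Then \eqref{conn} holds for $n\le s-1$. Every statement that holds for almost all $a$ holds at $a^k$ for all large $k$, and $a^{k+1}=a^k+e_1$ for infinitely many $k$.

\subsection*{Step 2: $H_s(\bar C^k)=0$ for all large $k$}

Put $M_k=H_s(\bar C^k)$. Then $\varinjlim M_k=0$. Each map $M_k\to M_{k+1}$ is surjective, since its cokernel embeds in $H_{s-1}(\cone(C^k\to C^{k+1}))=0$.

By Lemma \ref{small} and our assumption, $C^\infty$ is $s$-small. Hence so is $\bar C^1$. As $\bar C^1$ has no homology below degree $s$, we have $\Ext^s_\Lambda(\bar C^1,-)=\Hom_\Lambda(M_1,-)$. Thus $\varinjlim_k\Hom_\Lambda(M_1,M_k)=0$. So the surjection $M_1\to M_k$ is zero for all large $k$, and $M_k=0$.

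\subsection*{Step 3: a map to a product of trees}

For $i\in S'$ and $n\in\Z$, put
\[
V_i(n)=\langle u\alpha:\chi_i(u)\ge-n,\ \alpha\in\mathcal A\rangle\le A .
\]
These are $\Z[\ker\chi_i]$-submodules with union $A$, and $A_a\le V_i(a_i)$. We have $V_i(n)\ne V_i(n+1)$ for all $n$. Otherwise, by translation, all the $V_i(n)$ would be equal, and $A=V_i(0)$ would be finitely generated over $\Z Q_{\chi_i}$.

\begin{lemma}\label{tree}
For $i\in S'$ there are a $G$-set $T_i$, a $G$-map $\sigma_i:T_i\to T_i$, and points $y_{i,n}\in T_i$, defined for large $n$, such that:
\begin{enumerate}
\item $\sigma_i(y_{i,n})=y_{i,n+1}$;
\item the stabiliser of $y_{i,n}$ in $A$ is $V_i(n)$;
\item for each $g\in G$, we have $gy_{i,n+\chi_i(g)}=y_{i,n}$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $w\in G$ with $\chi_i(w)=1$, and a finitely generated $L\le G$ with $\pi(L)=\ker\chi_i$. Put $L^+=\langle L,wLw^{-1}\rangle$. Since $L^+/(L^+\cap A)\cong\ker\chi_i$ is finitely presented, $L^+\cap A$ is a finitely generated $\Z[\ker\chi_i]$-module. So it lies in some $V_i(p)$. The subgroup $M=V_i(p)L^+=V_i(p)L$ then satisfies $M\cap A=V_i(p)$ and $wMw^{-1}\le M$.

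Put $T_i=G/M$, $\sigma_i(xM)=xw^{-1}M$, and $y_{i,n}=w^{p-n}M$ for $n\ge p$. The map $\sigma_i$ is well defined because $wMw^{-1}\le M$. Statements (1) and (2) are clear. The stabilisers of the $y_{i,n}$ in $G$ increase with $n$. Their union contains $A$ and $L$, hence every element of $G$ on which $\chi_i$ vanishes. Applying this to $gw^{-\chi_i(g)}$ gives (3).
\end{proof}

Let $\OO=\Z[t_i:i\in S]$. For $i\in S'$ let $Y_i=\Z T_i$, with $t_i$ acting by $\sigma_i$. If $0\in S$, let $Y_0=\Z[t_0]$. Then $Y=\bigotimes_{i\in S}Y_i$ is an $\OO$-module. Regard $\Z$ as $\OO/(t_S)$. Then
\begin{equation}\label{top}
\Tor^\OO_{s+1}(\Z,Y)=H_{s+1}(t_S;Y)=0 ,
\end{equation}
because either $|S|=s$, or $|S|=s+1$ and $t_0$ is injective on $Y$.

For almost all $a$ define an additive map $\varphi:E(a)\to Y$ by
\[
\varphi(xA_a)=t_0^{\,a_0-\chi_0(x)}\otimes xy_{1,a_1}\otimes\dots\otimes xy_{s,a_s},
\]
omitting the first factor if $0\notin S$. It is well defined by Lemma \ref{tree}(2). By parts (1) and (3), each of the identities
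\[
\varphi t_i=t_i\varphi\ \ (i\in S),\qquad\varphi t_j=\varphi\ \ (j\notin S),\qquad\varphi r_g=\varphi\ \ (g\in G)
\]
holds for almost all $a$. Let $\theta:R\to\OO$ be the ring homomorphism that fixes $t_i$ for $i\in S$ and sends the other $t_j$, and all of $Q$, to $1$. Then $\varphi$ induces chain maps $K(f;E)_a\to K(\theta f;Y)$ for almost all $a$.

\begin{lemma}\label{nonzero}
For almost all $a$, the map $H_s(K(t_S;E)_a)\to H_s(t_S;Y)$ induced by $\varphi$ is non-zero.
\end{lemma}

\begin{proof}
Put $b=a-e_S$ and let $i\in S'$. For almost all $a$ there is $u\in Q_{b+e_i}$ with $\chi_i(u)=-b_i-1$. Indeed, suppose that $(b_j)_{j\in I}=\tau h+O(1)$. Choose $u\in Q$ with this value of $\chi_i$ at bounded distance from $-\tau\hat\chi_i$. For $j\in I\setminus\{i\}$,
\[
\chi_j(u)+b_j=\tau|\chi_j|\big(1-\langle\hat\chi_j,\hat\chi_i\rangle\big)+O(1),
\]
which is positive for large $\tau$. The elements $u\alpha$, $\alpha\in\mathcal A$, generate the non-zero $\Z[\ker\chi_i]$-module $V_i(b_i+1)/V_i(b_i)$. So there is an element
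\[
\alpha_i\in A_{b+e_i}\setminus V_i(b_i).
\]
It moves $y_{i,b_i}$, and it fixes $y_{j,b_j}$ for $j\in S'\setminus\{i\}$.

Choose $x\in G$ with $\chi_0(x)=a_0$, and form, using the multiplication of $\Z G$,
\[
\zeta=x(\alpha_1-1)\cdots(\alpha_s-1)A_b\in E(a-e_{S'}).
\]
The $\alpha_i$ commute, so $t_i\zeta=0$ for all $i\in S'$. Thus $\zeta$, placed in the summand indexed by $S'$, is an $s$-cycle of $K(t_S;E)_a$. Its image is
\[
\varphi(\zeta)=1\otimes x(\alpha_1-1)y_{1,b_1}\otimes\dots\otimes x(\alpha_s-1)y_{s,b_s}\ne0,
\]
again without the first factor if $0\notin S$. If $0\notin S$, there are no non-zero boundaries in degree $s$. If $0\in S$, the $S'$-component of every boundary lies in $t_0Y$, and $\varphi(\zeta)$ does not.
\end{proof}

\subsection*{Step 4: $H_s(\bar C^k)\ne0$ for infinitely many $k$}

Make $\Z[z]$ an $\OO$-algebra by $t_i\mapsto z^{n_i}$. By \eqref{rel}, every $\theta(\beta_q)$ maps to $0$ in $\Z[z]$.

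Take a large $k$ with $a^{k+1}=a^k+e_1$, and put $a=a^{k+1}$. For $l>k$, let $\mu=\theta(t^{a^l-a})$, and let $z^e$ be the image of this monomial in $\Z[z]$. There is a commutative diagram of complexes of $\OO$-modules
\[
\begin{array}{ccccc}
K(\theta\beta,t_S;\OO)&\longleftarrow&K(\theta\beta,t_1;\OO)&\longrightarrow&K(\theta\beta,t_1\mu;\OO)\\
\downarrow&&\downarrow&&\downarrow\\
\Z&\longleftarrow&\Z[z]/(z^{n_1})&\xrightarrow{\ z^e\ }&\Z[z]/(z^{n_1+e}).
\end{array}
\]
The lower row is in degree $0$, and the vertical arrows are given by the structure maps from $\OO$. The upper left arrow is the inclusion. The upper right arrow is the map $\cone(t_1)\to\cone(t_1\mu)$ given by the identity on the source and by $\mu$ on the target.

The upper row consists of bounded complexes of free modules. Take the derived tensor product with $Y$, pass to $H_s$, and precompose with the maps induced by $\varphi$. We obtain a commutative diagram
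\[
\begin{array}{ccccc}
H_s(K_{S,a})&\xleftarrow{\ f_1\ }&H_s(K_{\{1\},a})&\xrightarrow{\ f_2\ }&H_s(\cone(C^k\to C^l))\\
\ \ \downarrow{\scriptstyle f_3}&&\downarrow&&\downarrow\\
\Tor_s^\OO(\Z,Y)&\longleftarrow&\Tor_s^\OO(\Z[z]/(z^{n_1}),Y)&\xrightarrow{\ f_4\ }&\Tor_s^\OO(\Z[z]/(z^{n_1+e}),Y),
\end{array}
\]
in which $K_{\{1\},a}=\cone(C^k\to C^{k+1})$. The left square does not depend on $l$. We note three facts.

\begin{itemize}
\item \emph{$f_1$ is surjective.} Adjoin the elements of $S$ to $\{1\}$ one at a time. At each stage the last term of \eqref{les}, with $n=s$, vanishes by Proposition \ref{vanish}, because the list is $(s-1)$-adequate.
\item \emph{$f_3$ is non-zero.} Its composite with $H_s(K(t_S;E)_a)\to H_s(K_{S,a})$ is the map of Lemma \ref{nonzero}.
\item \emph{$f_4$ is injective.} The map $z^e:\Z[z]/(z^{n_1})\to\Z[z]/(z^{n_1+e})$ is injective. Its cokernel has a finite filtration with factors $\Z=\OO/(t_S)$, so $\Tor^\OO_{s+1}(-,Y)$ vanishes on it by \eqref{top}.
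\end{itemize}

By the first two facts there is $\omega\in H_s(K_{\{1\},a})$ with $f_3f_1(\omega)\ne0$. So the middle vertical arrow does not kill $\omega$. By the third fact, $f_2(\omega)\ne0$ for every $l>k$. Hence
\[
H_s(\bar C^k)=\varinjlim_lH_s(\cone(C^k\to C^l))\ne0 .
\]
This holds for infinitely many $k$, which contradicts Step 2. Theorem \ref{A} is proved.\qed

\section{Weak commutativity: proof of Theorem \ref{D}}

The group $H$ is a retract of $G=\X(H)$, which gives one implication. The case $m=1$ of the other is clear. So let $H$ be of type $F_m$ with $m\ge2$, and put $A=H'$ and $B=H/H'$. By Corollary \ref{B}, $A$ is an $m$-tame $\Z B$-module. By \cite[Thm.~A]{BK}, $G$ is finitely presented. It remains to show that $G$ is of type $FP_m$.

We recall the structure of $G$ from \cite{Sid}; see \cite[\S2]{BK}. Define $\rho:G\to H^3$ by $\rho(h)=(h,h,1)$ and $\rho(h^\psi)=(1,h,h)$. Its image is $\{(h_1,h_2,h_3):h_1h_2^{-1}h_3\in A\}$. Let $L$ be the kernel of the middle coordinate of $\rho$, and let $D$ be the kernel of the pair of outer coordinates. Then $[D,L]=1$, so $W=\ker\rho=D\cap L$ is central in $DL$. Also $G/DL\cong B$. By \cite[Prop.~2.3]{BK}, $L$ is finitely generated.

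\emph{Claim: $W$ is a finitely generated $\Z B$-module, and $\Delta(W)\subseteq\Delta(A)$.}

The central extension $1\to W\to L\to\rho(L)\to1$ gives an $H$-equivariant exact sequence
\[
H_2(\rho(L))\to W\to L/L',
\]
whose last term is a finitely generated abelian group. The group $\rho(L)\cong\{(h_1,h_3):h_1h_3\in A\}$ is an extension of $A\times A$ by $B$, with $b\in B$ acting as $(b,b^{-1})$. The group $H$ acts on it by conjugation in the first coordinate. By the Lyndon--Hochschild--Serre spectral sequence and the K\"unneth formula, $H_2(\rho(L))$ has a finite $H$-invariant filtration whose factors are subquotients of
\[
H_2(B),\qquad H_1(B;A\times A),\qquad H_0(B;H_2(A))^2,\qquad A\otimes_{\Z B}A .
\]
The first two are finitely generated abelian groups, since $\Z B$ is Noetherian. So is the third. Indeed, in the spectral sequence of $1\to A\to H\to B\to1$, the term $H_0(B;H_2(A))$ receives differentials only from subquotients of $H_2(B;A)$ and $H_3(B)$, and what survives embeds in $H_2(H)$. These three groups are finitely generated. The fourth module, with $H$ acting on the first factor, is a quotient of a finite direct sum of copies of $A$. The claim now follows from (BS).

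Let $N=\rho^{-1}(A^3)$. Then $Q=G/N\cong B\times B$ by the outer coordinates. This is the abelianisation of $G$, so $N\le DL$. Hence $1\le W\le N$ is a $G$-invariant central series of $N$, with factors $W$ and $A^3$. An element $(b,b')\in Q$ acts on the three copies of $A$ as $b$, $bb'$ and $b'$, and on $W$ as $bb'$.

If a module is pulled back along an epimorphism $p:Q\to B$, then so is its cone, because $p(Q_\xi)=B$ whenever $\xi$ is non-zero on $\ker p$. By the claim, the cone $\Delta$ of Theorem \ref{C} is therefore
\[
\{(\delta,0),\ (\delta,\delta),\ (0,\delta):\delta\in\Delta(A)\}.
\]
If $m$ of these vectors sum to zero, then the $m$-tameness of $A$, applied in each coordinate, shows that they all vanish. By Theorem \ref{C} with $\chi=0$, the group $G$ is of type $FP_m$.\qed

\end{document}
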